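# Conic bundles, cubic hypersurfaces, and their groups of birational transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen, Esser, Regeta, Urech and van Santen proved that a ruled variety $X$ is determined by the abstract group $\operatorname{Bir}(X)$, up to birational equivalence and automorphisms of the base field. We extend this beyond ruled varieties. The same conclusion holds for all cubic hypersurfaces of dimension at least two, which answers a question of Cantat, and for all fibrations in quadrics of dimension at least two. An arbitrary conic bundle is determined among conic bundles, and among all varieties of at most the same dimension.

## 1. Introduction

Throughout, $k$ is an uncountable algebraically closed field of characteristic zero, and varieties over $k$ are irreducible. A field isomorphism $k(X)\cong k(Y)$ is not assumed to be $k$-linear. It always preserves $k$, so it exists exactly when $Y$ is birational to a base change of $X$ by an automorphism of $k$ [CERUS, Lemma 2.1]. In that case $\operatorname{Bir}(X)\cong\operatorname{Bir}(Y)$. We study the converse.

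### Known results

Cantat [Ca] showed that $\operatorname{Bir}(\mathbb P^n)$ characterizes $\mathbb P^n$ birationally among varieties of dimension at most $n$. Regeta, Urech and van Santen [RUS1] removed the dimension hypothesis and showed that $\operatorname{Bir}(X)$ detects ruledness. The strongest result I know of is the following.

**Theorem 0** ([CERUS, Theorem 1.2]). *If $X$ is ruled and $\operatorname{Bir}(X)\cong \operatorname{Bir}(Y)$, then $k(X)\cong k(Y)$. In particular $Y$ is ruled.*

The same paper shows that non-uniruled varieties are never determined by their groups. It asks which uniruled non-ruled varieties are determined (Question 3.6), and it records Cantat's question for smooth cubic threefolds (Example 3.5). Its proof uses unipotent elements, which non-ruled varieties do not have. Groups of conic bundles have since been studied in [Fl], but to my knowledge no non-ruled variety was known to be determined by its group.

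### New results

Call a subfield $k\subset K\subset k(X)$ a *conic field* if $k(X)=K(C)$ for a smooth conic $C$ over $K$. Call $X$ a *conic bundle* if it has a conic field.

**Theorem A.** *Let $X,Y$ be varieties with $\operatorname{Bir}(X)\cong\operatorname{Bir}(Y)$ as abstract groups. Then $k(X)\cong k(Y)$ in each of the following cases.*

1. *$X=V\times W$, where $V$ is a cubic hypersurface of dimension at least $2$ and $W$ is any variety, possibly a point.*
2. *$X$ has a rational fibration whose generic fibre is a smooth quadric of dimension at least $2$.*
3. *$X$ is a conic bundle and $\dim Y\le\dim X$.*
4. *$X$ and $Y$ are both conic bundles.*

In (1) and (2) there is no hypothesis on $Y$. Case (1) answers Cantat's question. Birational smooth complex cubic threefolds are isomorphic, by [CG]. Hence two of them have isomorphic groups of birational transformations if and only if they are conjugate under $\operatorname{Aut}(\mathbb C)$.

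Theorem A rests on a structure theorem for all non-ruled conic bundles. We write $R_{K/L}$ for Weil restriction. A nontrivial $L$-torus is *simple* if it has no nontrivial proper $L$-subtorus.

**Theorem B.** *Let $X$ be non-ruled, with $k(X)=K(C)$ for a conic field $K$, and put $G=\operatorname{Aut}(C)$. Let $\Xi:\operatorname{Bir}(X)\to\operatorname{Bir}(Y)$ be an isomorphism, and let $L\subset k(Y)$ be the fixed field of $\Xi(G(K))$. Then there is an embedding $\iota:L\to K$, with $\iota(k)=k$ and of finite degree*
$$m=\dim Y-\dim X+1,$$
*and an $L$-isomorphism $k(Y)\cong L(R_{K/L}C)$ under which $\Xi|_{G(K)}$ is the natural action. Moreover, $R_{K/L}T$ is simple for every maximal $K$-torus $T\subset G$.*

I do not know whether $m>1$ can occur, and this is the reason for the hypotheses on $Y$ in (3) and (4). Note also that $\Xi$ need not be induced by a field isomorphism on the whole group, even for cubic threefolds [Zi].

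### Results used

Besides Theorem 0 and textbook facts, we use the following properties of the Zariski topology on $\operatorname{Bir}(Y)$.

**(R1)** Centralizers are closed. The identity component of a closed subgroup is closed and has countable index ([RUS2, Corollary 4.11]; see [RUS1, §2.1]).

**(R2)** Let $A\subset \operatorname{Bir}(Y)$ be closed, connected and commutative. Then $L=k(Y)^A$ is algebraically closed in $k(Y)$. The closure of $A$ in the group of birational transformations of the geometric generic fibre $Y_{\bar L}$ is a connected commutative algebraic group. This group is its own centralizer and has a dense orbit ([RUS1, Theorem 3.3, Corollaries 3.9 and 3.11]).

The algebraic group in (R2) and its action are canonical, so they descend to $L$. By Weil's regularization theorem, $k(Y)=L(P)$ for a torsor $P$ under a connected commutative $L$-group $S$, and $A\subset S(L)$ is Zariski dense. The idea of applying these facts to self-centralizing subgroups comes from [RUS1, CERUS].

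## 2. Tools

Let $E=k(Y)$. We identify $\operatorname{Bir}(Y)$ with $\operatorname{Aut}_kE$ by $g(f)=f\circ g^{-1}$. This group acts on derivations by $g\cdot D=gDg^{-1}$. In this section $k\subset L\subset E$, the field $L$ is algebraically closed in $E$, and a bar denotes extension of scalars from $L$ to $\bar L$.

### 2.1. Torsors under tori

Suppose $E=L(P)$, where $P$ is a torsor under an $L$-torus $S$ of dimension $m$ with character lattice $M$. Then $\bar E=\bar L(z_1,\dots,z_m)$, and $S$ scales the monomials $z^\chi$, $\chi\in M$. Let $\mathfrak s=\operatorname{Lie}S\subset\operatorname{Der}_LE$. Then $\operatorname{Der}_LE=E\otimes_L\mathfrak s$, and $\bar{\mathfrak s}$ consists of the derivations
$$\partial_a:z^\chi\mapsto a(\chi)z^\chi,\qquad a\in\operatorname{Hom}(M,\bar L).$$
We have
$$[z^\chi\partial_a,z^\psi\partial_b]=z^{\chi+\psi}\big(a(\psi)\partial_b-b(\chi)\partial_a\big).\tag{1}$$

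**Lemma 2.1.**

(a) *Let $\Gamma\subset S(L)$ be a Zariski dense subgroup. Then $E^\Gamma=L$ and $(\operatorname{Der}_LE)^\Gamma=\mathfrak s$. If $\mathfrak v\subset\operatorname{Der}_LE$ is a finite-dimensional $\Gamma$-stable $L$-subspace, then $\bar{\mathfrak v}$ is spanned by vector fields $z^\chi\partial_a$.*

(b) *If $S$ is simple and $0\ne v\in\mathfrak s$, then $\ker v=L$, and the stabilizer of $v$ in $\operatorname{Aut}_LE$ is $S(L)$.*

*Proof.* (a) The first two claims follow from density. The poles of the elements of $\mathfrak v$ form a $\Gamma$-stable proper closed subset of $P$, which must be empty. So $\mathfrak v$ is a subrepresentation of $\mathcal O(P)\otimes\mathfrak s$.

(b) Write $v=\partial_a$. The kernel of $a$ is a proper saturated Galois-stable sublattice of $M$, so it is zero. Thus distinct monomials have distinct eigenvalues under $v$.

Suppose $f/g$ is an eigenvector of $v$ with eigenvalue in $\bar L$, where $f,g\in\bar L[z_1,\dots,z_m]$ are coprime. Then $f\mid v(f)$ and $g\mid v(g)$. By degrees, $f$ and $g$ are eigenvectors, hence scalar multiples of monomials. So $\ker v=L$, and an $L$-automorphism commuting with $v$ scales each $z_i$. ∎

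### 2.2. Arcs

Let an $L$-group $H$ act birationally on $E/L$. An *arc* in $H$ is a rational map $\gamma:\mathbb A^1_L\dashrightarrow H$ defined at $0$, with $\gamma(0)=1$. Tori are unirational, so every tangent vector to a torus at $1$ is tangent to an arc.

An arc defines an automorphism of $E(\epsilon)$ over $L(\epsilon)$. Equivalently, it gives a family of birational transformations of $Y$, parametrized by a neighbourhood of $0$ in $\mathbb A^1_k$. Write $\dot\gamma\in\operatorname{Der}_LE$ for the derivative at $0$. We use two immediate facts.

* For $u\in L^*$, the arc $\gamma(u\epsilon)$ has derivative $u\dot\gamma$. As an automorphism of $E(\epsilon)$, it is the conjugate of $\gamma(\epsilon)$ by the $E$-automorphism $\epsilon\mapsto u\epsilon$.
* Consider an identity between products of fixed elements of $\operatorname{Bir}(Y)$ and arcs, possibly over different subfields. If it holds for infinitely many $\epsilon\in k$, then it holds identically and may be differentiated.

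**Lemma 2.2.** *Let a nontrivial $L$-torus $S$ act faithfully on $E/L$, and let $\phi\in\operatorname{Bir}(Y)$. If $\phi$ centralizes, or inverts, a subgroup of countable index in $S(L)$, then $\phi$ fixes $L$ pointwise.*

*Proof.* Choose an arc $\gamma$ in $S$ with $\dot\gamma\neq0$, and let $u\in L^*$. For the appropriate sign, $\phi s\phi^{-1}s^{\mp1}$ depends only on the coset of $s\in S(L)$. So the family $\phi\gamma(u\epsilon)\phi^{-1}\gamma(u\epsilon)^{\mp1}$ takes countably many values. As $k$ is uncountable, it is constant.

Differentiating gives $\phi\cdot(u\dot\gamma)=\pm u\dot\gamma$. Comparing with the case $u=1$ gives $\phi(u)=u$. ∎

### 2.3. Differentiating the constants

An abstract isomorphism is not known to preserve arcs. We use derivations of $k$ as a substitute.

Any finite collection of birational maps, subfields, torus actions and arcs is defined over a countable algebraically closed field $k_0\subset k$. Write $E=\operatorname{Frac}(E_0\otimes_{k_0}k)$ accordingly. Extend each $D\in\operatorname{Der}_{k_0}k$ to $E$ by $D(E_0)=0$, and set
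$$c_D(g)=D-g\cdot D\qquad(g\in\operatorname{Bir}(Y)).$$
Then $c_D(gh)=c_D(g)+g\cdot c_D(h)$, and $c_D(g)=0$ if $g$ is defined over $k_0$.

Suppose the data $(L,S,P)$ of §2.1 come from data $(L_0,S_0,P_0)$ over $k_0$. Then $D(L)\subset L$, and we may choose the $z_i$ with $Dz_i=0$. If $s\in S(L)$ acts by $z_i\mapsto s_iz_i$, direct computation gives
$$c_D(s)=\sum_i\frac{Ds_i}{s_i}\,z_i\frac{\partial}{\partial z_i}\ \in\ \mathfrak s.\tag{2}$$

In particular, let $\pi:\mathbb A^N_{L_0}\dashrightarrow S_0$ be a rational map. Choose $e_1,\dots,e_N\in k$ algebraically independent over $k_0$, hence over $L_0$, and choose $D_j\in\operatorname{Der}_{k_0}k$ with $D_je_i=\delta_{ij}$. Then $c_{D_j}(\pi(e))$ is the $j$-th logarithmic partial derivative of $\pi$ at the generic point $e$.

### 2.4. An elimination lemma

The next proof is a form of Abel's elimination method for functional equations, familiar from web geometry [PP]. It is essential that $U$ does not depend on the fields $L_j$.

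**Lemma 2.3.** *Let $d=\dim Y$. There is a finite set $U\subset L$, containing $1$, with the following property. For $j=1,2,3$, let $L_j\supset k$ be algebraically closed in $E$, and let $W_j\subset E$ be an $L_j$-subspace of dimension at most $d$. If $U\subset W_1+W_2+W_3$, then $L\subset L_j$ for some $j$.*

*Proof.* We may assume $L\ne k$. Let $x_1,\dots,x_r$ be a transcendence basis of $L/k$, and put $x^{(c)}=\sum_i c^ix_i$ for $c=1,\dots,3r$. Any $r$ of these form a transcendence basis.

Suppose $L\not\subset L_j$ for all $j$. Each $L_j$ contains at most $r-1$ of the $x^{(c)}$, so one of them, say $x$, lies in no $L_j$. Choose $\xi_j\in\operatorname{Der}_{L_j}E$ with $\xi_j(x)=1$.

For $0\neq b\in W_j$, consider the operator $Q(f)=\xi_j(f/b)$. It is $L_j$-linear and kills $b$, so it lowers the dimension of $W_j$. It maps each other $W_i$ into an $L_i$-space of dimension at most $(d+1)\dim W_i$. Indeed, if $(y_\nu)$ is a transcendence basis of $L_i/k$, then for $h\in L_i$ and $f\in W_i$,
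$$Q(hf)=h\,Q(f)+\sum_\nu\frac{\partial h}{\partial y_\nu}\,\xi_j(y_\nu)\frac fb,\qquad \frac{\partial h}{\partial y_\nu}\in L_i .$$
Replace the three spaces by these new ones and repeat, first until $W_1=0$, then until $W_2=0$, then until $W_3=0$. The number $o$ of steps is at most some $N$ depending only on $d$.

The composite operator kills the original space $W_1+W_2+W_3$. On $k[x]$ it has the form $\sum_{i\le o}a_i(d/dx)^i$, with $a_i\in E$ and $a_o\ne0$. If $i$ is least with $a_i\neq0$, it does not kill $x^i$. So we may take $U=\{(x^{(c)})^i: 1\le c\le3r,\ 0\le i\le N\}$. ∎

## 3. The group of a pointless conic

Let $X$ be non-ruled, and let $F=k(X)=K(C)$ for a conic field $K$. Then $C\subset\mathbb P^2_K$ is defined by an anisotropic form $q$. We have $G=\operatorname{Aut}(C)=\operatorname{SO}(q)$ and $G(K)=\operatorname{Aut}_KF$. We recall the classical geometry of this group; see [Di].

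We identify a *point* $w\in\mathbb P^2(K)$ with the half-turn about the axis $w$. The points are exactly the involutions of $G(K)$. Two distinct points commute if and only if they are orthogonal. Every element of $G(K)$ is a product of two points.

For a line $\Lambda\subset\mathbb P^2(K)$, let $T_\Lambda$ be the rotation group of the corresponding plane. These are the maximal $K$-tori of $G$, and every element of $\operatorname{Lie}G$ is tangent to one of them. For $w\in\Lambda$ we have $\Lambda=T_\Lambda(K)w$, and $w$ inverts $T_\Lambda$. Hence $G(K)$ is the union of the groups $T_\Lambda(K)$, and *a product of three collinear points is an involution*. We write $g(\Lambda)$ for the image of the line $\Lambda$ under $g\in G(K)$.

The group $T_\Lambda(K)$ is the norm-one group of a quadratic field extension $\tilde K/K$, and it is uncountable. Since $\tilde K^*/k^*$ embeds in a group of divisors, $T_\Lambda(K)/\{\pm1\}$ is free abelian. So $T_\Lambda(K)$ has no nontrivial divisible subgroup, and its torsion is $\{\pm1\}$. Call a pair of points $w,w'$ *oblique* if they are distinct and not orthogonal. Then $ww'$ has infinite order.

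We need two elementary facts about distinct lines $\Lambda_1,\Lambda_2$.

**(P1)** *Every point $u\notin\Lambda_1\cup\Lambda_2$ is collinear with an oblique pair in $\Lambda_1\times\Lambda_2$.* Orthogonality of the two intersection points is a closed condition on the pencil of lines through $u$. By anisotropy it fails for the line through $\Lambda_1\cap\Lambda_2$. So all but finitely many lines of the pencil work.

**(P2)** *At most two points $w$ satisfy $w(\Lambda_1)=\Lambda_2$.* If $a_i$ is a normal vector to $\Lambda_i$, then $w$ must be spanned by $a_1-\mu a_2$ with $\mu^2=q(a_1)/q(a_2)$.

**Lemma 3.1.**

(a) *The centralizer in $\operatorname{Bir}(X)$ of a subgroup of countable index in $T_\Lambda(K)$ is $T_\Lambda(K)$.*

(b) *The centralizer in $\operatorname{Bir}(X)$ of an element $g\in T_\Lambda(K)$ of infinite order normalizes $T_\Lambda(K)$.*

*Proof.* The centralizer in $G(K)$ of an element of infinite order of $T_\Lambda(K)$ is $T_\Lambda(K)$. Together with Lemma 2.2, this gives (a). In (b), the centralizer preserves $F^g=K$. So it normalizes $G(K)$, and therefore also the centralizer of $g$ in $G(K)$. ∎

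## 4. Proof of Theorem B

Identify $\operatorname{Bir}(X)$ and $\operatorname{Bir}(Y)$ by $\Xi$, so that one group acts on both $F$ and $E=k(Y)$. By Theorem 0, $Y$ is not ruled.

### Step 1. Each torus of $G$ becomes a simple torus

**Proposition 4.1.** *Let $\Lambda$ be a line and $L_\Lambda=E^{T_\Lambda(K)}$. Then $E$ is the function field of a torsor under a simple $L_\Lambda$-torus $S_\Lambda$, with $T_\Lambda(K)=S_\Lambda(L_\Lambda)$. Every point of $\Lambda$ fixes $L_\Lambda$ pointwise.*

*Proof.* By Lemma 3.1(a) and (R1), $A=T_\Lambda(K)$ is closed in $\operatorname{Bir}(Y)$, and $A^\circ$ has countable index. Apply (R2) to $A^\circ$ to obtain $L$, $S$ and $P$. As $S(L)$ centralizes $A^\circ$, Lemma 3.1(a) gives
$$A^\circ\subset S(L)\subset A.$$
So $S(L)$ is uncountable and has no nontrivial divisible subgroup. Therefore $S$ contains no $\mathbb G_a$. Nor is $S$ an abelian variety: by the Lang–Néron theorem, $S(L)$ would be finitely generated modulo a divisible subgroup, hence countable. So $S$ contains a nontrivial torus.

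By Lemma 2.2 applied to this torus, $A$ and the points of $\Lambda$ fix $L$ pointwise. Thus $L=L_\Lambda$. Since $S$ is self-centralizing on the generic fibre and $A^\circ$ is dense in it, $A=S(L)$.

It remains to show that every nontrivial subtorus $S'\subset S$ equals $S$. Suppose not, so that $Q=P/S'$ has positive dimension. A rational map $\varphi:Q\dashrightarrow S'$ defines a birational transformation $y\mapsto\varphi([y])y$ of $P$. It commutes with $S'(L)$, which is infinite and so contains an element of infinite order. By Lemma 3.1(b), it normalizes $S(L)$.

This means that $\varphi(s[y])\varphi([y])^{-1}$ is independent of $y$, for each $s\in S(L)$. So the domain of definition of $\varphi$ is stable under the dense subgroup $S(L)$, and $\varphi$ is a morphism.

But some $\varphi$ is not a morphism. A nonconstant rational map $\mathbb P^1_L\dashrightarrow S'$ has a pole, as $S'$ is affine. Compose it with a nonconstant rational function on $Q$ that takes this value at some geometric point. Any nonconstant function followed by a general Möbius transformation will do. This contradiction proves $S'=S$. ∎

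Put $\mathfrak s_\Lambda=\operatorname{Lie}S_\Lambda$. By simplicity, each $t\in T_\Lambda(K)$ of infinite order generates a dense subgroup of $S_\Lambda$. Hence
$$E^t=L_\Lambda,\qquad(\operatorname{Der}_{L_\Lambda}E)^t=\mathfrak s_\Lambda.\tag{3}$$
In particular, $g(L_\Lambda)=L_{g(\Lambda)}$ and $g\cdot\mathfrak s_\Lambda=\mathfrak s_{g(\Lambda)}$ for all $g\in G(K)$.

### Step 2. The field $L_\Lambda$ does not depend on $\Lambda$

Fix a line $\Lambda_1$. We first show that
$$L_{\Lambda_1}\subset L_\Lambda\quad\text{for some line }\Lambda\neq\Lambda_1.\tag{4}$$

Choose a line $\Lambda_2\ne\Lambda_1$ and a point $p\notin\Lambda_1\cup\Lambda_2$ with $p(\Lambda_1)\notin\{\Lambda_1,\Lambda_2\}$. For $w_1\in\Lambda_1$, let $w_2\in\Lambda_2$ be the point collinear with $p$ and $w_1$. Then $\rho=w_1w_2p=pw_2w_1$ is an involution. Consider the three lines
$$w_1(\Lambda_2),\qquad \rho(\Lambda_1)=pw_2(\Lambda_1),\qquad\rho w_1(\Lambda_2)=p(\Lambda_2).\tag{5}$$
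The first and third differ from $\Lambda_1$. By (P2), so does the second, except for at most two exceptional choices of $w_1$.

Let $U=\{f_1,\dots,f_N\}\subset L_{\Lambda_1}$ be given by Lemma 2.3. Fix points $u_i\in\Lambda_i$ and a nonconstant arc $\gamma$ in $S_{\Lambda_1}$. Choose $k_0$ as in §2.3 so that the following are defined over it: the actions of $S_{\Lambda_1}$ and $S_{\Lambda_2}$, the set $U$, the arc $\gamma$, the elements $p,u_1,u_2$, and the exceptional points. With $e_j,D_j$ as in §2.3, take
$$w_1=\gamma(e_1f_1+\dots+e_Nf_N)\,u_1 .$$
By (2),
$$c_{D_j}(w_1)=f_jv,$$
where $v\in\mathfrak s_{\Lambda_1}$ is the logarithmic derivative of $\gamma$ at the generic point $\sum e_jf_j$. So $v\neq0$. In particular, $w_1$ is not defined over $k_0$ and is not exceptional.

We do not know how $w_2$ depends on the $e_j$. But $w_2\in S_{\Lambda_2}(L_{\Lambda_2})u_2$, so (2) still gives $c_{D_j}(w_2)\in\mathfrak s_{\Lambda_2}$. Apply $c=c_{D_j}$ to $\rho^2=1$:
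$$c(w_1)+w_1\cdot c(w_2)+\rho\cdot c(w_1)+\rho w_1\cdot c(w_2)=0 .$$
Thus every $f_jv$ lies in the sum of the spaces $\mathfrak s_\Lambda$ for the three lines (5).

Choose $h\in E$ with $v(h)\ne0$. Then $U$ lies in the sum of the three spaces $\{\xi(h)/v(h):\xi\in\mathfrak s_\Lambda\}$. Each is an $L_\Lambda$-space of dimension at most $\dim Y$. Lemma 2.3 gives (4).

By (4) and Proposition 4.1, all points of $\Lambda_1\cup\Lambda$ fix $L_{\Lambda_1}$ pointwise. By (P1), any other point lies on a line $\Lambda'$ through an oblique pair $(w,w')\in\Lambda_1\times\Lambda$. By (3), $L_{\Lambda_1}\subset E^{ww'}=L_{\Lambda'}$, so that point fixes $L_{\Lambda_1}$ too. Therefore
$$L_{\Lambda_1}=E^{G(K)}=:L$$
for every line $\Lambda_1$. All the $S_\Lambda$ are $L$-tori of dimension $m:=\operatorname{trdeg}(E/L)$.

### Step 3. The space $\mathfrak h=\sum_\Lambda\mathfrak s_\Lambda$ has finite dimension over $L$

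Let $\mathcal D$ be the $L$-space of all derivations of $E$, not necessarily $k$-linear, that map $L$ into $L$. The group $G(K)$ acts $L$-linearly on it, and $(1-g)\mathcal D\subset\operatorname{Der}_LE$ for all $g\in G(K)$.

Suppose an oblique pair $w,w'$ on a line $\Lambda$ fixes a subspace $\mathcal V\subset\mathcal D$ pointwise. Let $u=tw\in\Lambda$, with $t\in T_\Lambda(K)$. For $D\in\mathcal V$, the derivation $(1-u)D=(1-t)D$ is fixed by $ww'$, so it lies in $\mathfrak s_\Lambda$ by (3). Hence $u$ fixes a subspace of codimension at most $m$ in $\mathcal V$.

Fix two distinct lines and an oblique pair on each. Let $\mathcal D_0\subset \mathcal D$ be the subspace fixed by these four points. Each point of the two lines fixes a subspace of codimension at most $m$ in $\mathcal D_0$. By (P1), every point fixes a subspace of codimension at most $3m$. So
$$\dim_L(1-g)\mathcal D_0\le 6m\qquad\text{for all }g\in G(K).\tag{6}$$

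Now take any finite list $S_1,\dots,S_r$ of the tori $S_\Lambda$, and put $\delta=\dim_L\sum\mathfrak s_i$. The inequality
$$\dim\sum_{i}(s_1\cdots s_{i-1})\cdot\mathfrak s_i\ \ge\ \delta\tag{7}$$
holds on an open neighbourhood of the identity in $S_1\times\dots\times S_r$. Indeed, linear independence of rational vector fields over $\bar L$ is witnessed by their values at finitely many general points of the generic fibre.

Choose dominant rational maps $\pi_i:\mathbb A^N_L\dashrightarrow S_i$. Choose $k_0$ over which these maps, the torus actions, the neighbourhood and the four points are defined. Put $s_i=\pi_i(e_{i1},\dots,e_{iN})$, where all the $e_{ij}\in k$ are algebraically independent over $k_0$. Then (7) holds.

The derivations $D_{ij}$ dual to the $e_{ij}$ lie in $\mathcal D_0$. For $g=s_1\cdots s_r$, formula (2) and the cocycle rule give
$$(1-g)D_{ij}=(s_1\cdots s_{i-1})\cdot c_{D_{ij}}(s_i).$$
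For fixed $i$, the vectors $c_{D_{ij}}(s_i)$ span $\mathfrak s_i$, by generic smoothness of $\pi_i$. So (6) and (7) give $\delta\le6m$. Hence $\dim_L\mathfrak h\le 6m$.

### Step 4. Identification of the generic fibre

The root computation in this step is in the spirit of Demazure [De].

The space $\mathfrak h$ is $G(K)$-stable. By Lemma 2.1(a), it is a representation of each $S_\Lambda$, so $[\mathfrak s_\Lambda,\mathfrak h]\subset\mathfrak h$. Thus $\mathfrak h$ is a Lie algebra.

Fix $S=S_\Lambda$ and use the notation of §2.1. By Lemma 2.1(b), distinct lines have distinct spaces $\mathfrak s_\Lambda$, so $\mathfrak h\neq\mathfrak s$. Since $S$ is simple, any Galois-stable subset of $M$ containing a nonzero element spans $M_{\mathbb Q}$. In particular, the weights of $\mathfrak h$ span $M_{\mathbb Q}$.

A point of $\Lambda$ inverts $S$, so it sends $z^\chi$ to a scalar multiple of $z^{-\chi}$. Hence, for any $G(K)$-stable subspace $\mathfrak v\subset \mathfrak h$,
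$$z^\chi\partial_a\in\bar{\mathfrak v}\ \Longrightarrow\ z^{-\chi}\partial_a\in\bar{\mathfrak v}.\tag{8}$$

*The algebra $\mathfrak h$ is semisimple.* Otherwise, the last nonzero term $\mathfrak n$ of the derived series of its radical is a $G(K)$-stable abelian ideal.

If $\mathfrak n\subset\mathfrak s$ and $\partial_a\in\bar{\mathfrak n}$, then (1) shows that $a$ vanishes on all weights of $\mathfrak h$, so $a=0$. If $\mathfrak n\not\subset\mathfrak s$, the weights $\chi$ of $\mathfrak n$ span $M_{\mathbb Q}$. By (8), each $z^{2\chi}$ is a ratio of two elements of the abelian algebra $\bar{\mathfrak n}$, so it is killed by $\mathfrak n$. Then $\mathfrak n$ kills a transcendence basis of $\bar E/\bar L$. Both cases give $\mathfrak n=0$, a contradiction.

*Its type is $A_1^m$.* The subalgebra $\bar{\mathfrak s}$ is diagonalizable and self-centralizing in $\bar{\mathfrak h}$, so it is a Cartan subalgebra. By (8), the root spaces of $\pm\alpha$ are spanned by $z^{\pm\alpha}\partial_a$ for the same $a$. Their bracket is $-2a(\alpha)\partial_a$, so we may take $a$ to be the coroot $\alpha^\vee$.

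For distinct simple roots $\alpha,\beta$, the difference $\alpha-\beta$ is not a root. So (1) gives
$$\alpha^\vee(\beta)\,\beta^\vee+\beta^\vee(\alpha)\,\alpha^\vee=0 .$$
Thus the simple roots $\alpha_1,\dots,\alpha_m$ are pairwise orthogonal. With $y_i=z^{\alpha_i}$,
$$\bar{\mathfrak h}=\bigoplus_{i=1}^m\big\langle\partial_{y_i},\ y_i\partial_{y_i},\ y_i^2\partial_{y_i}\big\rangle .$$

By simplicity of $S$, the Galois group permutes these factors transitively. So the adjoint group $H=\operatorname{Aut}(\mathfrak h)^\circ$ is $R_{K'/L}G'$, where $[K':L]=m$ and $G'=\operatorname{Aut}(C')$ for a conic $C'$ over $K'$. The variety of Borel subalgebras of $\mathfrak h$ is $\mathcal B=R_{K'/L}C'$.

The group $G(K)=\bigcup S_\Lambda(L)$ maps to $H(L)$. Its image is dense, because the $\mathfrak s_\Lambda$ span $\mathfrak h$. Sending a point to the subalgebra of vector fields vanishing there defines a $G(K)$-equivariant rational map
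$$\mu:Y_L\dashrightarrow\mathcal B$$
on the generic fibre. Over $\bar L$ it is the map $(y_1,\dots,y_m)$ to $(\mathbb P^1)^m$, so it is dominant and generically finite.

The branch divisor of $\mu$ is stable under a dense subgroup of $H$. Since $H$ acts transitively on $\mathcal B$, this divisor is empty. By purity of the branch locus and simple connectedness of $(\mathbb P^1)^m$, the map $\mu$ is birational.

Hence $E=L(R_{K'/L}C')$, and we obtain an injection
$$j:G(K)\hookrightarrow H(L)=G'(K').$$
Each $S_\Lambda$ embeds as a maximal torus of $H$. Such a torus has the form $R_{K'/L}T'$ for a maximal torus $T'\subset G'$. So $j(T_\Lambda(K))=T'(K')$.

### Step 5. Identification of the conic

Since $Y$ is not ruled, $C'$ has no $K'$-point, and §3 applies to $G'(K')$. On involutions, $j$ gives an injection $\mathbb P^2(K)\to\mathbb P^2(K')$.

It maps each line $\Lambda=T_\Lambda(K)w$ *onto* a line $T'(K')j(w)$, since $j(w)$ inverts $T'(K')$. Its image therefore contains a line, a point off that line, and all lines joining them. So it is surjective, and it is a collineation. It preserves orthogonality, which is commutation of distinct involutions.

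By the fundamental theorem of projective geometry, this collineation is semilinear with respect to a field isomorphism $K\cong K'$. Identify the two fields and the two planes accordingly. The two quadratic forms then have the same orthogonality relation, so they are proportional, and $C=C'$. The map $j$ is the identity on involutions, hence on $G(K)$.

Let $\iota$ be the composite $L\subset K'\cong K$. It preserves $k$ by [CERUS, Lemma 2.1]. Finally,
$$\dim Y=\operatorname{trdeg}_kL+m=\dim X-1+m,$$
and $R_{K/L}T_\Lambda=S_\Lambda$ is simple. This proves Theorem B. ∎

## 5. Conic bundles and quadric fibrations

By Theorem 0, in proving Theorem A we may assume that neither $X$ nor $Y$ is ruled. If $X$ has a conic field and $m=1$, Theorem B gives $E\cong K(C)=F$.

**Proof of Theorem A(3) and A(4).** In case (3), $1\le m=\dim Y-\dim X+1\le1$. Case (4) reduces to (3) after exchanging $X$ and $Y$ if necessary. ∎

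For the remaining cases we compare several conic fields $K_i\subset F$. Theorem B attaches to each a group $G_i$, a field $L_i\subset E$ and an embedding $\iota_i:L_i\to K_i$. The degree $m$ is the same for all $i$.

Write $\mathfrak g_i=\operatorname{Lie}G_i\subset\operatorname{Der}_{K_i}F$. The action of $R_{K_i/L_i}G_i$ gives an injection
$$\theta_i:\mathfrak g_i\to\operatorname{Der}_{L_i}E,\qquad\theta_i(\iota_i(u)v)=u\,\theta_i(v).$$
An arc $\gamma$ in $G_i$ gives an arc in $R_{K_i/L_i}G_i$. The value of the new arc at $u\in L_i$ is $\gamma(\iota_iu)$, and its derivative is $\theta_i(\dot\gamma)$. The two arcs have the same values at $\epsilon\in\mathbb Q$. So *identities between arcs transfer from $X$ to $Y$ and back*.

**Lemma 5.1.**

(a) *If $K_1\neq K_2$, then $\theta_1(\mathfrak g_1)\cap\theta_2(\mathfrak g_2)=0$.*

(b) *If $g\in\operatorname{Bir}(X)$ satisfies $g(K_1)=K_1$, then $g(L_1)=L_1$, and $\iota_1$ is $g$-equivariant.*

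*Proof.* (a) Suppose $\theta_1(v_1)=\theta_2(v_2)\ne0$, and let $T_i\subset G_i$ be the torus tangent to $v_i$. Lemma 2.1(b) gives first $L_1=L_2$ and then $T_1(K_1)=T_2(K_2)$. Taking fixed fields in $F$ gives $K_1=K_2$.

(b) The element $g$ normalizes $G_1(K_1)$, so it preserves $L_1$. Conjugating arcs by $g$ and differentiating gives $g\cdot\theta_1(v)=\theta_1(g\cdot v)$. Applying this to $v\neq0$ and to $\iota_1(u)v$ gives $\iota_1(gu)=g(\iota_1u)$. ∎

**Proof of Theorem A(2).** Put $n=\dim X$. Diagonalize the equation of the quadric, and adjoin $x_4/x_3,x_5/x_3,\dots$ to the base field. Then $F$ is the function field of a smooth quadric surface
$$a_0x_0^2+a_1x_1^2+a_2x_2^2+a_3x_3^2=0$$
over a field $K_0$ of transcendence degree $n-2$ over $k$. The fields $K_1=K_0(x_0/x_1)$ and $K_2=K_0(x_2/x_3)$ are conic fields.

Choose $g\in\operatorname{SO}(a_0x_0^2+a_1x_1^2)(K_0)$ of infinite order. It lies in $G_2(K_2)$, it preserves $K_1$, and it acts on $K_1$ with infinite order. On $Y$, it generates a dense subgroup of a simple $L_2$-torus $S$ as in §4, and $E^g=L_2$.

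Now apply Lemma 5.1(b). The minimal polynomials over $\iota_1L_1$ of the elements of $K_0$ have $g$-invariant coefficients. So $L_1\cap L_2=L_1^g$ has transcendence degree at least $n-2$ over $k$. Also $L_1^g\neq L_1$, because $\operatorname{Aut}(K_1/\iota_1L_1)$ is finite. Hence the $g$-stable field $L_1L_2$ strictly contains $L_2$ and has transcendence degree at most one over it.

If $m>1$, then $\operatorname{Der}_{L_1L_2}E$ is a nonzero $g$-stable $E$-subspace of $E\otimes_{L_2}\mathfrak s$. Its reduced row echelon basis, with respect to a basis of $\mathfrak s$, is fixed by $g$ and so lies in $\mathfrak s$. We obtain a nonzero element of $\mathfrak s$ that kills $L_1L_2\ne L_2$. This contradicts Lemma 2.1(b). So $m=1$. ∎

## 6. Cubic hypersurfaces

We keep the assumptions and notation of §5.

### 6.1. Four-term relations

**Proposition 6.1.** *Let $K_1,\dots,K_4$ be conic fields with $K_1\cap K_i=K_0\neq K_1$ for $i=2,3,4$. Let $\gamma_i$ be arcs in $G_i$ with $v_i=\dot\gamma_i\neq0$. Suppose that*
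$$\gamma_1(h)\gamma_2(h)\gamma_3(h)\gamma_4(h)=1$$
*for all but finitely many $h\in K_0$. Then $\operatorname{Tr}_{K_1/\iota_1L_1}(K_0)\subset K_0$.*

*Proof.* Let $\Omega$ be an algebraic closure of $E$. Let $\Sigma_i$ be the set of the $m$ embeddings $\sigma:K_i\to\Omega$ with $\sigma\iota_i=\mathrm{id}_{L_i}$. Since $L_i$ is algebraically closed in $E$, the group $\operatorname{Gal}(\Omega/E)$ is transitive on $\Sigma_i$. So the sets $O_i=\{\sigma|_{K_0}:\sigma\in\Sigma_i\}$ are Galois orbits, and any two are equal or disjoint.

Splitting the Weil restriction over $\bar L_i\subset\Omega$, we can write
$$\theta_i(fv_i)=\sum_{\sigma\in\Sigma_i}\sigma(f)\,v_{i,\sigma}\qquad(f\in K_i),$$
where the $v_{i,\sigma}\in\operatorname{Der}_k\Omega$ do not depend on $f$. Put $h=\epsilon f$ in the relation, with $f\in K_0$ and $\epsilon\in\mathbb Q$, and differentiate on $Y$:
$$\sum_i\sum_{\sigma\in\Sigma_i}\sigma(f)\,v_{i,\sigma}=0\qquad(f\in K_0).$$
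By Dedekind's independence of characters, the total coefficient of each embedding $K_0\to\Omega$ vanishes. Summing these coefficients over an orbit $O$ gives
$$\sum_{i:\,O_i=O}\theta_i(v_i)=0 .$$

Partition $\{1,2,3,4\}$ according to the orbits $O_i$. No class is a singleton, since $\theta_i(v_i)\ne0$. The class of $1$ does not have exactly two elements, by Lemma 5.1(a). So all the $O_i$ equal one orbit $O$.

Let $f\in K_0$. The element
$$u=\sum_{\sigma\in\Sigma_i}\sigma(f)=\frac m{|O|}\sum_{\tau\in O}\tau(f)$$
is then independent of $i$, and it lies in every $L_i$. Put $u_i=\iota_i(u)=\operatorname{Tr}_{K_i/\iota_iL_i}(f)$. We must show that $u_1\in K_0$, and we may assume $u\neq0$.

On $Y$, the identity $\prod_i\gamma_i(\epsilon)=1$ holds between automorphisms of $E(\epsilon)$. Conjugate it by $\epsilon\mapsto u^j\epsilon$, for $j\geq0$. Since $u\in\bigcap L_i$, specializing gives
$$\prod_i\gamma_i(u_i^j\epsilon)=1\quad\text{for almost all }\epsilon\in\mathbb Q.$$
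Now differentiate on $X$. This gives $\sum_iu_i^jv_i=0$ in $\operatorname{Der}_kF$ for all $j\ge0$. Taking an $F$-linear combination of these equations, we get
$$(u_1-u_2)(u_1-u_3)(u_1-u_4)\,v_1=0.$$
So $u_1\in K_1\cap K_i=K_0$ for some $i\neq1$. ∎

### 6.2. Triangles

Let $X=V\times W$ be as in Theorem A(1), and not ruled. A singular cubic is rational or a cone, and a smooth cubic surface is rational. So $V\subset\mathbb P^{r+2}$ is smooth, of dimension $r+1\geq3$.

Projection from a line $\ell\subset V$ gives a conic field $K_\ell=k(W\times\mathbb P^r)$, where $\mathbb P^r$ parametrizes the planes containing $\ell$. Write $L_\ell\subset K_\ell$ for the image of the corresponding embedding $\iota$. For a plane $\Pi\supset\ell$, projection from $\Pi$ gives a subfield $K_\Pi=k(W\times\mathbb P^{r-1})\subset K_\ell$.

**Lemma 6.2.** *If $\Pi\cap V$ is a union of three distinct lines $\ell_1,\ell_2,\ell_3$, then $\operatorname{Tr}_{K_{\ell_1}/L_{\ell_1}}(K_\Pi)\subset K_\Pi$.*

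*Proof.* Put $K_0=K_\Pi$. The generic $3$-space containing $\Pi$ cuts out a cubic surface $\mathcal S$ over $K_0$ with function field $F$. It is smooth away from $\Pi$ by Bertini's theorem. It is singular at $x\in\Pi$ only if the $3$-space lies in $T_xV$. That would force $x$ to be one of the finitely many singular points of $\Pi\cap V$, and the generic $3$-space lies in none of their tangent hyperplanes. So $\mathcal S$ is smooth.

The field $K_{\ell_j}$ corresponds to the conic fibration $\pi_j:\mathcal S\to\mathbb P^1_{K_0}$ given by the planes through $\ell_j$. Each $\pi_j$ is a morphism.

For $q\in\mathcal S(K_0)$, let $\tau_q$ be the involution sending $x$ to the third point of $\mathcal S$ on the line $\overline{qx}$. If a line meets $\mathcal S$ in exactly three distinct $K_0$-points $q,q',q''$, we have Manin's relation [Ma]
$$(\tau_q\tau_{q'}\tau_{q''})^2=1.\tag{9}$$
Indeed, a general plane through the line cuts out a smooth cubic curve. On it each factor, and hence their product, has the form $x\mapsto c-x$.

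The tangent plane of $\mathcal S$ is not constant along $\ell_3$, since $\mathcal S$ is smooth. So we may choose $p\in\ell_3(k)$, off $\ell_1\cup\ell_2$, whose tangent plane cuts out $\ell_3$ and a smooth conic $C_p$.

Choose an affine coordinate $h$ on the pencil of lines through $p$ in $\Pi$, such that the line $h=0$ meets $\Pi\cap V$ in exactly three points. For $j=1,2$, let $q_j(h)$ be the intersection of the line with parameter $h$ and $\ell_j$.

The involution $\tau_{q_j(h)}$ is the half-turn with centre $q_j(h)$ of the generic conic of $\pi_j$. Put $w_j=\tau_{q_j(0)}$. Then $\delta_j(h)=\tau_{q_j(h)}w_j$ is an arc in the automorphism group of that conic. Its derivative is nonzero, because the map from centres to half-turns is an immersion.

Put $\rho=w_1w_2\tau_p=\tau_pw_2w_1$. For almost all $h\in K_0$, relation (9) for $q_1(h),q_2(h),p$ reads
$$\delta_1(h)\cdot{}^{w_1}\delta_2(h)\cdot{}^{\rho}\delta_1(h)\cdot{}^{\rho w_1}\delta_2(h)=1,$$
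where ${}^g\delta=g\delta g^{-1}$. The conjugating elements fix $K_0$ pointwise. So this is a four-term relation between arcs for the conic fields
$$K_1=K_{\ell_1},\quad K_2=w_1(K_{\ell_2}),\quad K_3=\tau_pw_2(K_{\ell_1}),\quad K_4=\tau_p(K_{\ell_2}).$$

We check that $K_1\neq K_i$ for $i\ne1$. We have $K_2\neq K_1$, since $w_1$ fixes $K_{\ell_1}$ and $K_{\ell_1}\neq K_{\ell_2}$.

The map $\tau_p$ contracts $C_p$ to $p$. Neither $\pi_1$ nor $\pi_2$ is constant on $C_p$, because the plane of $C_p$ contains $\ell_3$ and is not $\Pi$. Since $\pi_j=(\pi_j\tau_p)\tau_p$, neither $\pi_1\tau_p$ nor $\pi_2\tau_p$ is regular at $p$.

On the other hand, $\pi_1$ and $\pi_1w_2$ are regular at $p$, as the line $h=0$ is not contained in $\mathcal S$. Two maps to $\mathbb P^1_{K_0}$ defining the same subfield differ by a Möbius transformation, so they have the same domain. Hence $\tau_p(K_{\ell_2})\ne K_{\ell_1}$ and $\tau_p(K_{\ell_1})\neq w_2(K_{\ell_1})$. That is, $K_4\ne K_1$ and $K_3\neq K_1$.

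The fields $K_0,\dots,K_4$ are algebraically closed in $F$, and $K_1,\dots,K_4$ have transcendence degree one over $K_0$. So $K_1\cap K_i=K_0$ for $i=2,3,4$, and Proposition 6.1 applies. ∎

### 6.3. Proof of Theorem A(1)

For a line $\ell\subset V$, the planes with singular residual conic form the discriminant quintic $\Delta\subset\mathbb P^r$. For a general line on a smooth cubic threefold, this quintic is a smooth plane curve [Hu, Chapter 5, §1].

Choose $\ell$ general in a smooth three-dimensional linear section of $V$. Then $\Delta$ has a smooth plane section, so it is a reduced irreducible quintic. At a smooth point of $\Delta$, the residual conic consists of two distinct lines. The residual conic contains $\ell$ only along a proper linear subspace of $\mathbb P^r$. So the set $Z\subset\mathbb P^r(k)$ of planes cutting out three distinct lines is dense in $\Delta$. In particular, **$Z$ lies on no quadric**.

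Write $K_*=k(W)$, $K=K_\ell=K_*(x_1,\dots,x_r)$ and $L=L_\ell$. Let $\bar K$ be an algebraic closure of $K$, and let $\sigma:K\to\bar K$ be any $L$-embedding. Put
$$x=(1,x_1,\dots,x_r),\qquad y=\sigma(x).$$
We claim that $y=x$.

For $z=(z_0,\dots,z_r)\in\bar K^{r+1}$, define
$$\xi_z=\sum_{i=1}^r(z_i-z_0x_i)\frac{\partial}{\partial x_i}\in\operatorname{Der}_{K_*}\bar K.$$
This is linear in $z$, and $\xi_x=0$.

Let $z\in k^{r+1}$ represent a plane $\Pi\in Z$. Then $K_\Pi$ is generated over $K_*$ by the ratios $l(x)/l'(x)$, where $l,l'$ are nonzero linear forms over $k$ vanishing at $z$. So $\xi_z$ kills $K_\Pi$.

By Lemma 6.2 and Newton's identities, the characteristic polynomial for $K/L$ of any element of $K_\Pi$ has coefficients in $K_\Pi\cap L$. So $\sigma(K_\Pi)$ is algebraic over $K_\Pi$, and $\xi_z$ kills it too. In particular, $\xi_z$ kills $\sigma(K_*)$ and all the ratios $l(y)/l'(y)$. The latter condition says that
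$$\xi_z(y)\wedge y\wedge z=0 .\tag{10}$$

The left side of (10) is a homogeneous quadratic function of $z$. Since $Z$ lies on no quadric, (10) holds for all $z\in\bar K^{r+1}$. Replacing $z$ by $z+x$ and subtracting gives
$$\xi_z(y)\wedge y\wedge x=0\qquad\text{for all }z.\tag{11}$$

The $\xi_z$ with $[z]\in Z$ span the $r$-dimensional space $\operatorname{Der}_{K_*}\bar K$, so this whole space kills $\sigma(K_*)$. A derivation in it that also kills $y$ kills $\sigma(K)$, and is therefore zero. Hence the vectors $\xi_z(y)$ fill out $0\oplus\bar K^r$. Together with $y$ they span $\bar K^{r+1}$, which has dimension at least three. So (11) forces $y\wedge x=0$, that is, $y=x$.

As $\sigma$ was arbitrary, $k(x_1,\dots,x_r)\subset L$. If $W$ is a point, this already gives $L=K$.

In general, the generic conic $C$ is defined over $k(x_1,\dots,x_r)$, hence over $L$. So $\operatorname{Aut}(C)$ has a maximal torus of the form $T=T_0\times_LK$. The one-dimensional torus $T_0$ embeds in the $m$-dimensional torus $R_{K/L}T$, which is simple by Theorem B. Hence $m=1$, and $k(Y)\cong k(X)$. ∎

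## References

[Ca] S. Cantat, *Morphisms between Cremona groups, and characterization of rational varieties*, Compos. Math. 150 (2014).

[CERUS] N. Chen, L. Esser, A. Regeta, C. Urech, I. van Santen, *Characterizing varieties using birational transformations*, arXiv:2512.02837.

[CG] C. H. Clemens, P. A. Griffiths, *The intermediate Jacobian of the cubic threefold*, Ann. of Math. 95 (1972), 281–356.

[De] M. Demazure, *Sous-groupes algébriques de rang maximum du groupe de Cremona*, Ann. Sci. École Norm. Sup. 3 (1970).

[Di] J. Dieudonné, *La géométrie des groupes classiques*, Springer.

[Fl] E. Floris, *Remarks on the group of birational selfmaps of a conic fibration*, arXiv:2602.12946.

[Hu] D. Huybrechts, *The geometry of cubic hypersurfaces*, Cambridge University Press, 2023.

[Ma] Yu. I. Manin, *Cubic forms*, North-Holland.

[PP] J. V. Pereira, L. Pirio, *An invitation to web geometry*, Springer, 2015.

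[RUS1] A. Regeta, C. Urech, I. van Santen, *Group theoretical characterizations of rationality*, arXiv:2409.07864.

[RUS2] A. Regeta, C. Urech, I. van Santen, *The structure of algebraic families of birational transformations*, preprint, 2024.

[Zi] S. Zikas, *Rigid birational involutions of $\mathbb P^3$ and cubic threefolds*, arXiv:2111.04711.
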